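# Every 3-sphere of positive Ricci curvature contains at least g+3 minimal surfaces of genus g

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Riemannian 3-sphere of positive Ricci curvature contains at least $g+3$ embedded minimal surfaces of genus $g$, for every $g\ge2$, with area bounded independently of $g$. The best previous bounds were four surfaces for $g=2$ and one surface for $g\ge3$.

## 1. Introduction

Let $\mathfrak n_g$ be the largest number such that every metric of positive Ricci curvature on $S^3$ has at least $\mathfrak n_g$ closed embedded minimal surfaces of genus $g$. The best results known to us are:

- $\mathfrak n_0=4$, by Wang–Zhou [WZ];
- $\mathfrak n_1\ge5$, by Chu–Li [CL];
- $\mathfrak n_2\ge4$, by Chu–Li–Wang [CLW2];
- $\mathfrak n_g\ge1$ for $g\ge3$, by Chu [C], with area at most twice the first Simon–Smith width.

For the round metric, symmetry gives many noncongruent examples of each large genus [KKMS, KM]. For generic metrics, Chu–Stern [CS] construct doublings along a sequence of genera. These constructions do not bound $\mathfrak n_g$.

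**Theorem 1.** *Let $h$ be a metric of positive Ricci curvature on $S^3\subset\mathbb R^4$, and let $w$ be the largest $h$-area of a round 2-sphere. For every $g\ge2$ and $\varepsilon>0$, there are at least $g+3$ distinct closed connected embedded $h$-minimal surfaces of genus $g$ and area less than $2w+\varepsilon$. In particular*
$$\mathfrak n_g\ge g+3 .$$

Thus $\mathfrak n_g$ grows at least linearly; its growth was asked about in [C, §1.1]. We also get $\mathfrak n_2\ge5$. Chu–Li [CL] conjectured that the number of genus two minimal surfaces exceeds the cup length of the space of genus two Lawson surfaces. That space is $(S^3/Q_{48})\times S^3$ [CLW2], of cup length four. So Theorem 1 proves their conjecture in positive Ricci curvature.

We use the same min-max results as [CLW2], and add two topological results. The first replaces the class-by-class verification of hypothesis (2) in the enumerative min-max theorem [CLW2, Theorem 1.1]. Let $\mathcal E$ be the space of smooth closed connected genus $g$ surfaces in $S^3$, with the smooth topology. The other terms are recalled in §2.

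**Theorem 2.** *Let $\Gamma\subset S^3$ be a Heegaard surface of genus $g\ge2$. There is $\rho>0$ with the following property. Let $H:[0,1]\times D\to\mathcal S_{\le g}$ be a pinch-off deformation such that $H(0,\cdot)$ is a continuous map into $\mathcal E$, and $\mathbf F(H(1,x),\Gamma)<\rho$ for all $x$. Then $H(0,\cdot)$ is null-homotopic in $\mathcal E$.*

The second concerns a family of doubled spheres with $g+1$ freely moving necks. Under any pinch-off deformation, the parameters that keep genus $g$ carry a cup product of length $g+2$ (Proposition 10).

The idea of combining 5-sweepouts with the homology that survives a pinch-off is due to Chu [C]. Configuration spaces of necks also govern the gluing construction of [CS]. The graphs in §3 play the role that Hopf links play in [CLW2].

## 2. Background

Throughout, $g\ge2$. Homology, cohomology and linking numbers have $\mathbb Z_2$ coefficients.

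### 2.1 Definitions

We follow [CLW2, §2] and [C, §2].

A *punctate surface* is a closed set $S\subset S^3$ of finite area that is a smooth orientable surface away from a finite set $P$. After discarding its isolated points, it must be the common boundary of two disjoint open sets that fill its complement. This divides $S^3\setminus S$ into two *sides* $U_\pm$. Points and the empty set are allowed. The genus of $S$ is the total genus of $S\setminus P$, and $\mathcal S_{\le g}$ is the set of punctate surfaces of genus at most $g$. The distance $\mathbf F$ is the sum of the flat and varifold distances.

A *family* means a Simon–Smith family. This is a map $x\mapsto S_x$ on a compact polyhedron such that:

- the area is continuous;
- the set $\{(x,p):p\in S_x\}$ is closed;
- as $x'\to x$, we have $S_{x'}\to S_x$ smoothly away from a finite set $P_x$ of uniformly bounded size.

The labellings of the sides form a double cover of the parameter space. Its class $\lambda\in H^1$ is the usual sweepout class. For a continuous labelling, the sets $\{(x,p):p\in U_\pm(x)\}$ are open.

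A *pinch-off deformation* is a family $H$ on $[0,1]\times X$ such that each path $\tau\mapsto H(\tau,x)$ is locally an isotopy, except at finitely many points of spacetime. At an exceptional point one of two things happens:

- some components shrink to a point, which afterwards moves smoothly;
- a neck pinches to a double cone, which afterwards persists or splits into two discs.

### 2.2 Quoted results

We use two results from min-max theory.

**(A) Optimal families.** *Let $h$ have positive Ricci curvature, let $\Phi:X\to\mathcal S_{\le g}$ be a family, and let $L$ exceed both $w$ and $\max\operatorname{area}\Phi$. Suppose $h$ has exactly $m<\infty$ embedded minimal surfaces of genus $g$ and area at most $L$. Then there are genus $g$ Heegaard surfaces $\Gamma_1,\dots,\Gamma_m$ with the following property. For every $\rho>0$ there are a pinch-off deformation $H:[0,1]\times X\to\mathcal S_{\le g}$ with $H(0,\cdot)=\Phi$, possibly empty subpolyhedra $D_1,\dots,D_m\subset X$, and continuous functions $f_i:D_i\to[0,1]$, such that:*

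1. *if $H(1,x)$ has genus $g$, then $x\in D_1\cup\dots\cup D_m$;*
2. *for $x\in D_i$, the surface $H(f_i(x),x)$ has genus $g$ and is within $\mathbf F$-distance $\rho$ of $\Gamma_i$.*

This is the optimal family theorem of [CLW1], restated as [CLW2, Theorem 2.3], combined with the metric perturbation [CLW2, Proposition 2.4], as in [CLW2, §§3.2–3.3]. The $\Gamma_i$ are minimal for a nearby metric of positive Ricci curvature, so they are Heegaard surfaces [L]. The positive width assumed there is ensured by adjoining a sweepout by round spheres to $\Phi$.

**(B) Genus zero surfaces do not form 5-sweepouts.** *For every family in $\mathcal S_{\le g}$, the class $\lambda^5$ vanishes on an open neighbourhood of the set of genus zero parameters.*

By [CLW1, Proposition 2.23], the family over a polyhedral neighbourhood of that set can be deformed to genus zero. By [CL, §3.5], $\lambda^5=0$ for a genus zero family. This is the combination used in [CLW2, §4.5].

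We also use four classical facts.

- **(C1)** Two disjoint closed connected incompressible surfaces of positive genus in $\Sigma_g\times\mathbb R$ cobound a product [W, §3].
- **(C2)** Let $N$ be a compact connected orientable irreducible 3-manifold with nonempty boundary. The space of surfaces isotopic to a given closed connected orientable incompressible surface of positive genus in $N$ is weakly contractible. This is due to Hatcher and Ivanov; see [H, Theorem 1(a)].
- **(C3)** The components of $\operatorname{Diff}(\Sigma_g)$ are contractible [EE].
- **(C4)** For $n\ge3$, the ordered configuration space splits as $\operatorname{Conf}_n(S^2)\cong PSL_2(\mathbb C)\times\mathcal M_{0,n}$. The space $\mathcal M_{0,n}$ is aspherical. Its fundamental group is the pure mapping class group of the $n$-punctured sphere, and it injects into the outer automorphism group of the fundamental group of that surface [FM].

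### 2.3 Two lemmas

To *cap* a punctate surface, remove small balls around $P$ with boundaries transverse to $S$, and close up the resulting circles by disjoint discs inside the balls. This gives a smooth closed surface of no larger genus. The balls can be chosen to avoid any given compact set that misses $P$. A single component of $S\setminus P$ can be capped in the same way.

**Lemma 3.** *The genus of a punctate surface equals the rank of the linking pairing $H_1(U_+)\times H_1(U_-)\to\mathbb Z_2$.*

*Proof.* For a smooth closed surface this follows from Alexander duality and Mayer–Vietoris. Finitely many cycles in $U_\pm$ lie on the corresponding sides of some capping, so the rank is at most the genus.

Conversely, let $a^\pm$ denote the push-offs into $U_\pm$ of a cycle $a$ on $S\setminus P$. Then $a\cdot b=\operatorname{lk}(a^+,b^-)+\operatorname{lk}(b^+,a^-)$. So the intersection form, whose rank is twice the genus, has at most twice the rank of the linking pairing. ∎

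**Lemma 4.** *Let $S_\tau$, $0\le\tau\le1$, be a path of a pinch-off deformation. Every tame finite graph $G_1\subset S^3\setminus S_1$ is the end of an ambient isotopy of graphs $G_\tau\subset S^3\setminus S_\tau$. In particular, the genus of $S_\tau$ is nonincreasing.*

*Proof.* If the graph has been carried back to a positive time, it can be held fixed a little longer, by closedness. So it suffices to reach the infimum $\tau_0$ of the attainable times.

Consider a short interval $[\tau_0,\tau_1]$. After an ambient isotopy, $S_\tau$ is constant on this interval outside finitely many disjoint balls in which a double cone splits. For $\tau>\tau_0$, the surface meets each such ball in two disjoint properly embedded discs. They cut the ball into two half-balls and a slab $D^2\times I$. By general position, the graph can be isotoped out of these pieces without meeting $S_\tau$. Do this, and then hold the graph fixed back to time $\tau_0$.

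The last assertion follows by applying this to links and using Lemma 3. ∎

## 3. Proof of Theorem 2

In this section graphs are finite and piecewise geodesic in the round metric, so finite unions of graphs are graphs. Any tame graph can be made piecewise geodesic by a small isotopy.

A *spine pair* $(G_+,G_-)$ is a pair of spines of the two handlebodies of a genus $g$ Heegaard splitting. Its complement is $\Sigma_g\times\mathbb R$, and its linking pairing has rank $g$. By Lemma 3,

$$\text{a closed connected surface separating $G_+$ from $G_-$ has genus at least $g$.}\tag{1}$$

A *core* is a pair $C=(C_+,C_-)$ of disjoint connected graphs with $C_\pm\supset G_\pm$ for some spine pair. Let $\mathcal E(C)\subset\mathcal E$ consist of the surfaces that separate $C_+$ from $C_-$.

**Lemma 5.** *If $\mathcal E(C)$ is nonempty, it is weakly contractible.*

*Proof.* Put $N=S^3\setminus(C_+\cup C_-)$. By (1), no sphere separates $C_+$ from $C_-$. Both graphs are connected, so $N$ is irreducible.

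Every $\Sigma\in\mathcal E(C)$ is incompressible in $S^3\setminus(G_+\cup G_-)$, and hence in $N$. Indeed, after a compression, some component of genus less than $g$ would still separate $G_+$ from $G_-$. By (C2), it remains to show that $\mathcal E(C)$ is connected. We use a cut-and-paste argument in the spirit of [ST].

Let $\Sigma,\Sigma'\in\mathcal E(C)$. By irreducibility and incompressibility, we may isotope them in $N$ so that they are transverse and no intersection curve bounds a disc in either. Let $R,R'$ be their closed sides containing $C_+$.

The surfaces $\partial(R\cap R')$ and $\partial(R\cup R')$ are assembled from the pieces of $\Sigma$ and $\Sigma'$ cut along $\Sigma\cap\Sigma'$, with each piece used once. No piece is a disc. Hence all their components have $\chi\le0$, and the total Euler characteristic is $2(2-2g)$. Each of the two surfaces has a component separating $C_+$ from $C_-$. By (1), both of these components have genus exactly $g$.

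Push the one in $\partial(R\cap R')$ into the interior of $R\cap R'$ and smooth it. This gives $\Sigma''\in\mathcal E(C)$ disjoint from $\Sigma$ and $\Sigma'$. The region between $\Sigma''$ and $\Sigma$ misses $C_\pm$, and it is a product by (C1). The same holds for $\Sigma'$. So $\Sigma$ and $\Sigma'$ are isotopic in $N$. ∎

**Lemma 6.** *Let $Y$ be a compact polyhedron, and let $\mathcal V_\pm\subset Y\times S^3$ be open sets with connected fibres $V_\pm(y)$. Suppose that each pair $(V_+(y),V_-(y))$ contains a spine pair and lies on opposite sides of some member of $\mathcal S_{\le g}$. Let $Y'\subset Y$ be a subpolyhedron, and let $f:Y'\to\mathcal E$ be continuous, with $f(y)$ separating $V_+(y)$ from $V_-(y)$. Then $f$ extends continuously to $Y$.*

*Proof.* Call a core $C$ *valid at* $y$ if $C_\pm\subset V_\pm(y)$. This is an open condition on $y$. By connectedness, finitely many cores valid at $y$ are contained in a single valid core. A valid core has $\mathcal E(C)\ne\emptyset$: cap the given punctate surface, take a component separating $C_+$ from $C_-$, and use (1).

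Let $d=\dim Y$. Choose a triangulation $T_d$ of $(Y,Y')$ so fine that each $d$-simplex $\sigma$ has a core $C(\sigma)$ valid on all of $\sigma$.

Now descend on $k$. Subdivide the $k$-skeleton of $T_{k+1}$ to obtain $T_k$. By the first paragraph and compactness, we can do this so that each $k$-simplex $\sigma$ of $T_k$ has a core $C(\sigma)$ that is valid on $\sigma$ and contains the cores already assigned to higher-dimensional simplices containing $\sigma$.

The $k$-simplices of $T_k$, for $0\le k\le d$, are the cells of a CW structure on $(Y,Y')$. If $\sigma'\subset\sigma$, then $\mathcal E(C(\sigma'))\subset\mathcal E(C(\sigma))$. Each cell $\sigma\subset Y'$ is mapped by $f$ into $\mathcal E(C(\sigma))$. By Lemma 5, we can extend $f$ over the remaining cells in order of increasing dimension, keeping $f(\sigma)\subset\mathcal E(C(\sigma))$. ∎

*Proof of Theorem 2.* We construct $\mathcal V_\pm$ over $[0,1]\times D$.

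**Time $\tau=1$.** Let $W_\pm$ be the open handlebodies bounded by $\Gamma$, with spines $G_\pm$. Choose points $p_\pm\in G_\pm$ and small balls $B_\pm\Subset W_\pm$ around them. Choose a compact neighbourhood $\mathcal R$ of the identity in $SO(4)$ with $\mathcal RG_\pm\subset W_\pm$ and $\mathcal Rp_\pm\subset B_\pm$.

As $\mathbf F(S,\Gamma)\to0$, the area of $S$ in $\mathcal RG_\pm\cup B_\pm$ tends to zero. We obtain the following.

- The components of $B_\pm\setminus S$ have total relative perimeter at most $2\operatorname{area}(S\cap B_\pm)$. By the relative isoperimetric inequality, one component $B_\pm(S)$ fills a fraction of $B_\pm$ tending to one.
- By flat convergence, $B_+(S)$ and $B_-(S)$ eventually lie on opposite sides of $S$.
- By the kinematic formula, the measure of $\{R\in\mathcal R:RG_\pm\cap S\ne\emptyset\}$ tends to zero. So does the measure of $\{R\in\mathcal R:Rp_\pm\notin B_\pm(S)\}$.

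For $S=H(1,x)$, let $V_\pm(1,x)$ be the component of $W_\pm\setminus S$ containing $B_\pm(S)$. If $\rho$ is small, these two sets contain a spine pair $(RG_+,RG_-)$.

Label the sides so that $V_\pm(1,x)\subset U_\pm(1,x)$. A compact connected subset of $B_\pm(S)$ with more than half the volume of $B_\pm$ misses all nearby members of the family. Hence this labelling is continuous, and it extends over $[0,1]\times D$.

**Times $\tau<1$.** By Lemma 4, the sides $U_\pm$ of $S=H(\tau,x)$ contain a spine pair. Let $V_\pm(\tau,x)$ be the components of $U_\pm$ containing it.

These components do not depend on the spine pair. Each component of $S\setminus P$ separates the simply connected manifold $S^3\setminus P$, so the dual graph of $S\setminus P$ is a tree. By capping and (1), every edge on the path from $V_+$ to $V_-$ represents a surface of genus at least $g$. The total genus is at most $g$. So this path is a single edge, namely the unique component of positive genus.

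**Conclusion.** The sets $\mathcal V_\pm$ are open. Indeed, a small neighbourhood of any point of $V_\pm(\tau,x)$ lies in a compact connected subset of $V_\pm(\tau,x)$ containing the relevant spine. When $\tau=1$, include also a compact connected subset of $B_\pm(S)$ with more than half the volume of $B_\pm$. This compact set misses the surface for all nearby parameters, and so stays in $V_\pm$.

Apply Lemma 6 to the map equal to $H(0,\cdot)$ on $\{0\}\times D$ and to the constant $\Gamma$ on $\{1\}\times D$. The extension is the required null-homotopy. ∎

## 4. Doubled spheres with $g+1$ necks

Regard $S^3$ as the unit quaternions. Write its points as $v+\sqrt{1-v^2}\,y$, with $v\in[-1,1]$ and $y\in S^2\subset\mathbb R^3$. The points $\pm1$ are the *poles*.

Fix pairwise nonparallel unit vectors $a_0,\dots,a_g\in\mathbb R^3$. Fix $\delta\in(0,\frac14)$ so small that, for every $y_j\in S^2$, the function
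$$Q_j(y)=|y-y_j|^2+\delta\,\big(a_j\cdot(y-y_j)\big)^2$$
is a Morse function on $S^2$ with exactly two critical points. For $r_j\in[-1,1]$ put
$$q_j=(1-|r_j|)Q_j-r_j,\qquad f=q_0q_1\cdots q_g,\qquad \Delta_j=\{q_j\le0\}.$$
The *hole* $\Delta_j$ is empty for $r_j<0$ and is the point $y_j$ for $r_j=0$. For $r_j>0$ it is a disc around $y_j$ or all of $S^2$. The $\delta$-term prevents two holes from sharing a boundary arc.

Let $\eta(t)=\mu^2(1-t^2)^2$, where $\mu>0$ and $5^{g+1}\mu^2\le1/16$. For $|t|<1$ define
$$S=\big\{(v,y):\ q_j(y)\ge0\text{ for all }j,\quad (v-t)^2=\eta(t)f(y)\big\}.\tag{2}$$
Since $|q_j|\le5$, we have $|v-t|\le(1-|t|)/2$ on $S$. For $t=\pm1$ put $S=\{\pm1\}$.

For $x=(u,t,(y_j,r_j)_{j=0}^g)$ with $u\in S^3$, set $\Phi(x)=u\cdot S$. Let $E_j$ be $u$ times the meridian through $y_j$, joining the two poles. Our parameter space is
$$X=S^3\times[-1,1]\times\big(S^2\times[0,1]\big)^{g+1}.$$
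Negative values of $r_j$ are used only in Lemma 9. Let $\mathcal C\subset X$ be the set where $|t|<1$, all $r_j>0$, and the holes are pairwise disjoint.

**Lemma 7.** *Allowing all $r_j\in[-1,1]$, the map $\Phi$ is a family in $\mathcal S_{\le g}$. Its sides can be labelled continuously so that the following hold.*

1. *For $|t|<1$, the group $H_1(U_-)$ is generated by the cycles $E_i+E_j$ with $r_i,r_j>0$. If $r_j\ge0$, then $E_j$ misses $U_+$.*
2. *The genus is zero unless $|t|<1$, all $r_j<1$, and $y_i\ne y_j$ for some $i,j$ with $r_i,r_j>0$.*
3. *The genus is $g$ exactly on $\mathcal C$, and $\Phi:\mathcal C\to\mathcal E$ is continuous.*
4. *For small $\mu$, all members have $h$-area less than $2w+\varepsilon$.*

*Proof.* Take $u=1$ except in part 4.

For $|t|<1$, let $P_x$ consist of the points $(t,y)\in S$ at which two of the $q_j$ vanish, or some $q_j$ has a critical zero. This set has bounded size. To see this, let $i\ne j$ and $|r_i|,|r_j|<1$. A common point at infinity of the complex quadrics $y\cdot y=1$, $q_i=0$ and $q_j=0$ would satisfy
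$$y\cdot y=a_i\cdot y=a_j\cdot y=0.$$
This is impossible, since $y$ would be a multiple of the real vector $a_i\times a_j$. So the intersection is finite, with at most eight points by Bézout's theorem.

Near any other point of $S$, and for all nearby parameters, (2) is the regular zero set of $(v-t)^2-\eta f$. Its sides are
$$U_+=\{q_j>0\text{ for all }j,\ (v-t)^2<\eta f\},\qquad U_-=S^3\setminus(S\cup U_+).$$
For $t=\pm1$ take $P_x=S$ and $U_+=\emptyset$. Closedness and smooth convergence away from $P_x$ follow.

The surfaces are semialgebraic of bounded complexity. By Crofton's formula, their area in a ball of radius $s$ is $O(s^2)$, uniformly in $x$. Hence area is continuous, and $\Phi$ is a family.

Put $N=\bigcup_j\{q_j<0\}$. The set $U_-$ is the union of the two open sets
$$\big(U_-\cap\{\pm(v-t)>0\}\big)\cup\big((-1,1)\times N\big).$$
Each contracts along meridians to a pole, and they intersect in $(-1,1)\times N$. Each component of $N$ contains some $y_j$ with $r_j>0$. Mayer–Vietoris now gives part 1. With Lemma 3, this gives the genus bound and part 2.

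If $\Delta_i\cap\Delta_j\neq\emptyset$, then $E_i+E_j$ bounds in the complement of $U_+$. So genus $g$ forces $x\in\mathcal C$. On $\mathcal C$, the surface is the smooth double of a sphere with $g+1$ holes. This proves part 3.

For part 4, the area element of the graph $v=b(y)$, multiplied by $u$, is at most $J_u(b(y),y)+c|\nabla b|$. Here $J_u(v,y)$ is the area element of the level sphere. It is uniformly continuous, and $\int J_u(t,y)\,dy\le w$.

Up to a null set, (2) consists of the two graphs $b=t\pm\mu(1-t^2)\sqrt f$ over a subset of $\{f>0\}$. By the coarea and Crofton formulas, $\int_{\{f>0\}}|\nabla\sqrt f|$ is bounded independently of $x$. So the area is at most $2w+o(1)$ as $\mu\to0$. ∎

Define an open set $M$ with $\mathcal C\subset M\subset X$ by
$$M=\big\{|t|<1,\ \ 0<r_j<1\text{ for all }j,\ \ y_0\ne y_1,\ \ y_j\notin\{y_0,y_1\}\text{ for }j\ge2\big\}.$$
It is a manifold of dimension $3g+7$. Moving $(y_0,y_1,y_2)$ to $(\infty,0,1)$ by a Möbius map shows that
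$$M\cong S^3\times PSL_2(\mathbb C)\times(\mathbb C^*)^{g-2}\times\mathbb R^{g+2}\simeq S^3\times\mathbb{RP}^3\times(S^1)^{g-2}.\tag{3}$$
Thus $H^{g+4}(M)=\mathbb Z_2$. Its generator $\kappa$ is a product of $1+3+(g-2)=g+2$ classes of positive degree.

**Lemma 8.** *Let $D\subset\mathcal C$ be a compact polyhedron. If $\Phi|_D$ is null-homotopic in $\mathcal E$, then the inclusion $D\to M$ is null-homotopic.*

*Proof.* We may assume that $D$ is connected. By isotopy extension, the bundle with fibres $U_+(x)$ is trivial over every loop in $D$. Projection to $y$ is a fibrewise homotopy equivalence $U_+(x)\to S^2\setminus\{y_0,\dots,y_g\}$. By (C4), the map $D\to\mathcal M_{0,g+1}$ is therefore trivial on $\pi_1$, and hence null-homotopic.

It follows that $x\mapsto(y_j)$ is homotopic in $\operatorname{Conf}_{g+1}(S^2)$ to $x\mapsto(A(x)y_j^*)$, for a fixed configuration $(y_j^*)$ and a map $A:D\to SO(3)$.

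Move $t$ to $0$, shrink all $r_j$ to a common tiny value, let $\delta$ go to $0$, and then follow this homotopy of configurations. This deforms $\Phi|_D$ within $\mathcal E$ to $x\mapsto R(x)\Sigma_*$. Here $\Sigma_*$ is a fixed surface, and $R(x)$ corresponds to $(u(x),A(x))$ under the homeomorphism $S^3\times SO(3)\cong SO(4)$. It remains to show that $R$ is null-homotopic.

The fibration $\operatorname{Emb}(\Sigma_*,S^3)\to\mathcal E$ has fibre $\operatorname{Diff}(\Sigma_*)$. The map $x\mapsto R(x)|_{\Sigma_*}$ is homotopic into a fibre, so it is null-homotopic by (C3). Evaluate an embedding and its derivative at a fixed orthonormal tangent frame of $\Sigma_*$, and apply Gram–Schmidt. This gives a continuous map
$$\operatorname{Emb}(\Sigma_*,S^3)\to V_3(\mathbb R^4)\cong SO(4)$$
that sends $R|_{\Sigma_*}$ to $R$. Hence $R$ is null-homotopic. ∎

## 5. The surfaces that keep genus $g$

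Fix a pinch-off deformation $H$ of $\Phi|_X$. Put $\mathbb X=[0,1]\times X$, and identify $X$ with $\{0\}\times X$. Identify $S^2$ with $\mathbb C\cup\{\infty\}$ by stereographic projection. The notation $|y_i-y_j|$ still means distance in $\mathbb R^3$.

Let $\bar F\subset X$ be the set where $u=1$, $y_0=\infty$, and $y_j=y_1$, $r_j=0$ for all $j\ge2$. In the coordinates $(t,r_0,r_1,y_1)$,
$$\bar F=[-1,1]\times[0,1]^2\times S^2\ \supset\ F:=(-1,1)\times(0,1)^2\times\mathbb C .$$
By Lemma 7(2), the genus is zero on $\bar F\setminus F$.

**Lemma 9.** *There are a compact set $Z\subset\mathbb X$ on which $H$ has positive genus, and a class $\Lambda\in H^5(\mathbb X,\mathbb X\setminus Z)$ whose restriction to $H^5_c(F)$ is nonzero.*

*Proof.* We complete the two-hole family to a 5-sweepout by adding surfaces of genus zero.

Take $u=1$, $y_0=\infty$ and $r_2=\dots=r_g=-1$, and let $t,r_0,r_1\in[-1,1]$ and $y_1\in S^2$ vary. The function $q_1$ depends only on the image $\xi$ of $(r_1,y_1)$ in the suspension of $S^2$, which is a 3-sphere. The surface is independent of $\xi$ when $r_0=1$, and independent of $(r_0,\xi)$ when $t=\pm1$.

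We therefore get a family on the suspension of the cone on this 3-sphere, which is a closed 5-ball $B$. It contains a copy of $F$ as an open subset, and the genus is zero outside this copy. On $\partial B$ we have $r_0=-1$, and the surfaces are $(v-t)^2=\eta(t)q_1(y)$.

Deform this boundary family in two stages. First let $\delta$ go to $0$. There is only one hole, so the proof of Lemma 7 shows that this is a genus zero family. Now $q_1$ is the restriction of an affine function $\ell_\xi$ on $\mathbb R^3$, and the $\ell_\xi$ meet each ray of nonzero affine functions exactly once. Second, use the homotopy
$$(v-t)^2=\eta(t)\,\ell_\xi\big((1-s+s\sqrt{1-v^2})\,y\big),\qquad 0\le s\le1.\tag{4}$$
It ends at $(v-t)^2=\eta(t)\ell_\xi(x')$, where $x'=\sqrt{1-v^2}\,y$.

Let $\mathbb{RP}^5$ be the projectivized span of $v^2$ and the affine functions of $(v,x')$. Each point outside the hyperplane of affine functions is uniquely represented by $\ell(x')-(v-t)^2$, with $t\in\mathbb R$ and $\ell$ affine. The end of (4) is the family of zero sets over the boundary of the 5-ball
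$$B'=\{|t|\le1,\ \ \ell=\nu\,\eta(t)\ell_\xi,\ \ 0\le\nu\le1\}.$$

We check that (4), and the zero sets over $\mathbb{RP}^5\setminus\operatorname{int}B'$, are genus zero families. Away from the poles, each surface has an equation $\alpha(v)\,a\cdot y=\beta(v)$, where $a\in\mathbb R^3$ and $\alpha>0$ and $\beta$ are analytic on $(-1,1)$.

- If $a=0$, then $\beta$ has only simple zeros in $(-1,1)$. For the polynomial family, this holds because the functions $-(v-t)^2$ with $|t|<1$ lie in $\operatorname{int}B'$.
- If $a\ne0$, then $\alpha|a|\not\equiv\pm\beta$. In (4) this holds because the surface stays away from the poles. In the polynomial family it holds because $\sqrt{1-v^2}$ is not a polynomial.

So, apart from finitely many points, each surface is a regular zero set made of level spheres, or of annuli swept out by circles in the levels of $v$. Semialgebraicity gives a uniform bound on the number of exceptional points, and continuity of area as before.

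Replace $B'$ by $B$ together with a collar carrying the two homotopies. This gives a family on a space $\mathcal P\cong\mathbb{RP}^5$ that has genus zero outside $F$. On the hyperplane it is the standard family of round spheres. Hence $\lambda\neq0$, and so $\lambda^5\ne0$ on $\mathcal P$.

Join $\mathcal P$ to $\mathbb X$ by the cylinder $\bar F\times[-1,0]$, on which $r_2=\dots=r_g$ runs from $-1$ to $0$. All gluings are semialgebraic, so we obtain a family on a compact polyhedron $Y$. By (B), $\lambda^5$ lifts to a class $\Lambda\in H^5(Y,Y\setminus Z)$, with $Z$ a compact set of parameters of positive genus.

The restriction of $\Lambda$ to $\mathcal P$ is nonzero and supported in $F$, so it is nonzero in $H_c^5(F)$. The set $Z$ misses $(\bar F\setminus F)\times[-1,0]$, so the same holds at the other end of the cylinder. Restrict $Z$ and $\Lambda$ to $\mathbb X$. ∎

**Proposition 10.** *Let $D\subset M$ be a compact polyhedron containing every $x$ for which $H(1,x)$ has genus $g$. Then $\kappa|_D\ne0$.*

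*Proof.* **Step 1: surviving homology.** Extend the labelling of sides from $X$ to $\mathbb X$. Say that a 1-cycle in $U_\pm(0,x)$ *survives to time $\tau$* if, placed at $s=0$ in
$$\{(s,p)\in[0,1]\times S^3:\ p\in U_\pm(s\tau,x)\},$$
it is homologous there to a cycle at $s=1$. Such homologies on opposite sides are disjoint, so they preserve linking numbers.

Let $V=\{c\in\mathbb Z_2^{g+1}:\sum c_j=0\}$. Write $e_0,\dots,e_g$ for the standard basis of $\mathbb Z_2^{g+1}$, and put $E_c=\sum c_jE_j$. For $|t|<1$ define subspaces
$$A_-(\tau,x)=\{c\in V:\ r_j>0\text{ whenever }c_j=1,\text{ and }E_c\text{ survives to time }\tau\},$$
$$A_+(\tau,x)=\{c\mapsto\operatorname{lk}(\gamma,E_c):\ \gamma\subset U_+(0,x)\text{ survives to time }\tau\}\subset V^*.$$
For $|t|=1$ put $A_\pm=0$. These subspaces have three properties.

- (i) An element of $A_\pm(\tau,x)$ belongs to $A_\pm$ at all nearby parameters. This holds because homologies have compact support, and $E_c$ varies continuously with $x$.
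- (ii) If $H(\tau,x)$ has positive genus, then $A_+\ne0$ and $A_-\ne0$. Indeed, Lemma 3 gives linked cycles on opposite sides. Carry them back to time $0$ by Lemma 4, and apply Lemma 7(1).
- (iii) If $A_-=V$ and $A_+=V^*$, then $H(\tau,x)$ has genus $g$, by Lemma 3.

Assign a *type* in $\{1,\dots,g\}$ to each nonzero element as follows.

- The type of $c\in V$ is the largest $j$ with $c_j=1$.
- The type of $\varphi\in V^*$ is the least $j\ge2$ with $\varphi(e_1+e_j)=1$. If there is none, the type is $1$; in that case $\varphi(e_0+e_j)=1$ for all $j\ge1$.

Elements of distinct types are linearly independent. Let $O_j^\pm\subset\mathbb X$ be the set where $A_\pm$ contains an element of type $j$. It is open by (i). Choose continuous functions $\phi_j^\pm\ge0$ that are positive exactly on $O_j^\pm$.

**Step 2: a class supported on genus $g$ surfaces.** Define
$$\Theta=\big(\phi_j^+-\phi_1^+,\ \phi_j^--\phi_1^-\big)_{j=2}^g:\ \mathbb X\to\mathbb R^{2g-2}.$$
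Let $\theta$ be the pullback of the generator of $H^{2g-2}(\mathbb R^{2g-2},\mathbb R^{2g-2}\setminus0)$. Put $T=Z\cap\Theta^{-1}(0)$ and
$$\Omega=\Lambda\smile\theta\in H^{2g+3}(\mathbb X,\mathbb X\setminus T).$$

At a point of $T$, for each sign, all the $\phi_j^\pm$ are equal. By (ii), one of them is positive. So all types occur, and by (iii), $H$ has genus $g$ on $T$. By Lemmas 4 and 7(3), $T$ is a compact subset of $[0,1]\times M$. Hence the restrictions $\Omega_\tau\in H_c^{2g+3}(M)$ do not depend on $\tau$.

**Step 3: $\Omega_0\ne0$.** On $X$ define, for $2\le j\le g$,
$$\psi_1^-=\min(r_0,r_1),\qquad\psi_j^-=r_j,$$
$$\psi_1^+=\min\big(|y_1-y_0|,\,2|y_2-y_0|,\dots,2|y_g-y_0|\big),\qquad\psi_j^+=4|y_j-y_1|.$$
For every $j\ge1$, if $\phi_j^\pm>0$ then $\psi_j^\pm>0$. This follows from the definition of type, because $E_i+E_j=0$ when $y_i=y_j$.

Form $\Theta'$ and $\theta'$ from the $\psi_j^\pm$ as in Step 2. Suppose that $(1-s)\Theta+s\Theta'$ vanishes at a point of $Z\cap X$, for some $s\in[0,1]$. For each sign, the numbers $(1-s)\phi_j^\pm+s\psi_j^\pm$ are then equal and positive. So all $\psi_j^\pm$ are positive. Together with Lemma 7(2), this puts the point in $M$. The linear homotopy therefore keeps the support in a compact subset of $M$, and
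$$\Omega_0=\Lambda\smile\theta'\quad\text{in }H_c^{2g+3}(M).$$

Let $\Pi\subset M$ be given by
$$u=1,\qquad y_0=\infty,\qquad y_1=z\in\mathbb C,\qquad y_j=z+s_j\ \text{ with } s_j\in(0,\infty)\quad(j\ge2).$$
It is closed in $M$, and $\Pi\cong F\times(0,\infty)^{g-1}\times(0,1)^{g-1}$ has dimension $2g+3$. We evaluate $\Omega_0$ on $\Pi$.

At a zero of $\Theta'$ we have $|y_j-y_1|\le\frac14|y_1-y_0|$ for all $j\ge2$. Near any point of $\Pi$ satisfying these inequalities, $\psi_1^+=|y_1-y_0|$. On $\Pi$ we also have
$$\frac{|y_j-y_1|}{|y_1-y_0|}=\frac{s_j}{\sqrt{1+|z+s_j|^2}}.$$
The quadratic equation $16s^2=1+|z+s|^2$ has exactly one positive root $s(z)$, and this root is simple. So the zero set of $\Theta'$ in $\Pi$ is the following graph over $F$:
$$s_j=s(z),\qquad r_j=\min(r_0,r_1)\qquad(2\le j\le g).$$
Near this graph, the components of $\Theta'$ are coordinates on the fibres of $\Pi\to F$. Hence $\theta'|_\Pi$ is the Thom class of the graph, and $\langle\Omega_0,[\Pi]\rangle$ is the value of $\Lambda$ on the graph.

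For $\nu\in[0,1]$, define $\iota_\nu:F\to X$ by
$$y_j=z+\nu s(z),\qquad r_j=\nu\min(r_0,r_1)\qquad(2\le j\le g).$$
Along this homotopy $|y_j-y_1|\le\frac14|y_1-y_0|$, so it extends continuously to $\bar F$. By Lemma 7(2), it sends $\bar F\setminus F$ to parameters of genus zero, which lie outside $Z$.

Now $\iota_1$ parametrizes the graph and $\iota_0$ is the inclusion. Lemma 9 therefore gives $\langle\Omega_0,[\Pi]\rangle=1$.

**Step 4: duality.** We have shown that $\Omega_1=\Omega_0\neq0$. Since $\dim M=(2g+3)+(g+4)$ and $\kappa$ generates $H^{g+4}(M)$, Poincaré duality gives $\Omega_1\smile\kappa\ne0$.

By Step 2, $\Omega_1$ is supported in $D$. If $\kappa|_D$ were zero, then $\kappa$ would vanish on a neighbourhood of $D$, and this product would be zero. ∎

## 6. Proof of Theorem 1

Suppose that $h$ has at most $g+2$ embedded minimal surfaces of genus $g$ and area less than $2w+\varepsilon$. By Lemma 7(4), choose $\mu$ and $L$ with
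$$\max\big(w,\ \max_X\operatorname{area}\Phi\big)<L<2w+\varepsilon .$$
Apply (A) to $\Phi|_X$. It gives Heegaard surfaces $\Gamma_1,\dots,\Gamma_m$ with $m\le g+2$. Choose $\rho$ small enough that Theorem 2 holds for each $\Gamma_i$, and let $H$, $D_i$ and $f_i$ be as in (A).

The genus does not increase along $H$, so $D_i\subset\mathcal C$ by Lemma 7(3). Theorem 2, applied to $(\tau,x)\mapsto H(\tau f_i(x),x)$, shows that $\Phi|_{D_i}$ is null-homotopic in $\mathcal E$. By Lemma 8, every class of positive degree on $M$ vanishes on $D_i$.

Put $D=D_1\cup\dots\cup D_m$. By (3), $\kappa=\kappa_1\smile\dots\smile\kappa_{g+2}$, with each $\kappa_i$ of positive degree. For $i\le m$, the class $\kappa_i|_D$ lifts to $H^*(D,D_i)$. The product of these lifts lies in $H^*(D,D)=0$, so $\kappa|_D=0$.

But $D$ contains every $x$ for which $H(1,x)$ has genus $g$. This contradicts Proposition 10. ∎

## References

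- [C] A. C.-P. Chu, *Minimal surfaces with arbitrary genus in 3-spheres of positive Ricci curvature*, arXiv:2508.06019.
- [CL] A. C.-P. Chu and Y. Li, *Existence of 5 minimal tori in 3-spheres of positive Ricci curvature*, arXiv:2409.09315.
- [CLW1] A. C.-P. Chu, Y. Li and Zhihan Wang, *Min-max theory and minimal surfaces with prescribed genus*, arXiv:2507.23239 (numbering as cited in [CLW2]).
- [CLW2] A. C.-P. Chu, Y. Li and Zhihan Wang, *An enumerative min-max theorem for minimal surfaces*, arXiv:2601.01736.
- [CS] A. C.-P. Chu and D. Stern, *Minimal surface doublings and electrostatics for Schrödinger operators*, arXiv:2509.18630.
- [EE] C. Earle and J. Eells, *A fibre bundle description of Teichmüller theory*, J. Differential Geom. 3 (1969).
- [FM] B. Farb and D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.
- [H] A. Hatcher, *Spaces of incompressible surfaces*, arXiv:math/9906074.
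- [KKMS] M. Karpukhin, R. Kusner, P. McGrath and D. Stern, *Embedded minimal surfaces in $\mathbb S^3$ and $\mathbb B^3$ via equivariant eigenvalue optimization*, arXiv:2402.13121.
- [KM] N. Kapouleas and P. McGrath, *New minimal surface doublings of the Clifford torus and contributions to questions of Yau*, arXiv:2411.00613.
- [L] H. B. Lawson, *The unknottedness of minimal embeddings*, Invent. Math. 11 (1970).
- [ST] M. Scharlemann and A. Thompson, *Finding disjoint Seifert surfaces*, Bull. London Math. Soc. 20 (1988).
- [W] F. Waldhausen, *On irreducible 3-manifolds which are sufficiently large*, Ann. of Math. 87 (1968).
- [WZ] Zhichao Wang and X. Zhou, *Existence of four minimal spheres in $S^3$ with a bumpy metric*, arXiv:2305.08755.
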